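# Smooth points of the Hilbert scheme of a threefold: nonreducedness and linkage

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible component of the Hilbert scheme of points on a smooth threefold, other than the smoothable one, is generically nonreduced. In particular Hilb$^d(\mathbb C^3)$ is nonreduced for all $d\ge 78$. This settles the reducedness problem in the last open dimension. In characteristic zero we then determine the smooth locus: a point is smooth if and only if its ideal is licci. Finally, we give a licci ideal with no broken Gorenstein structure. The last two results decide the main conjecture of Jelisiejew, Ramkumar and Sammartano in characteristic zero.

## 1. Introduction

Let $k$ be an algebraically closed field, $S=k[x,y,z]$, and $H_d=\operatorname{Hilb}^d(\mathbb A^3)$. The *smoothable component* of $H_d$ is the closure of the locus of $d$ distinct points. An ideal is *licci* if it is in the linkage class of a complete intersection. For ideals of $S$ we mean this locally at each point of the support.

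### Previous results

Fogarty [Fo] proved that Hilbert schemes of points on smooth surfaces are smooth. Iarrobino [Ia] proved that $H_d$ is reducible for $d\geq78$. Nonreducedness of Hilbert schemes of points on $\mathbb A^n$ was proved by Jelisiejew for $n\ge16$ [Je1], by Szachniewicz for $n\ge 6$ [Sz], and by Jelisiejew for $n\ge4$ [Je2]. The case $n=3$ remained open; see [Je2] and [Je3, Problem XIV]. The expectation that only the smoothable component of $H_d$ is generically reduced is recorded in [JRS].

Jelisiejew, Ramkumar and Sammartano [JRS] conjectured that the following are equivalent for a *smoothable* point $[I]\in H_d$:

1. $S/I$ has a broken Gorenstein structure;
2. $[I]$ is a smooth point;
3. $I$ is licci.

The implication (3)⇒(2) is due to Buchweitz [Bu]. The paper [JRS] proves (1)⇒(2), and the full equivalence for monomial ideals and for $d\le6$. In characteristic zero, Guerrieri, Ni and Weyman proved that grade three perfect ideals with Betti numbers of Dynkin type are licci, and classified the grade three licci ideals [GNW1, GNW2].

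### New results

**Theorem A.** *In any characteristic, every smooth point of $H_d$ is smoothable. Equivalently, every irreducible component other than the smoothable one is generically nonreduced. The same holds for the scheme of commuting triples of $d\times d$ matrices, and for $\operatorname{Quot}^d(\mathcal O_X^{\oplus r})$ on any smooth quasi-projective threefold $X$.*

Thus these schemes are nonreduced whenever they are reducible. This applies to Hilb$^d(\mathbb C^3)$ for $d\ge78$, and to commuting triples for $d\ge32$ by [Gu]. In every characteristic it applies to $H_d$ for $d\ge96$. Indeed, the translates of the colength $96$ ideals between $(x,y,z)^8$ and $(x,y,z)^7$ form a family of dimension $291>3\cdot 96$.

**Theorem B.** *In characteristic zero, $[I]\in H_d$ is a smooth point if and only if $I$ is licci.*

No smoothability hypothesis is needed. We deduce a homological characterization of licci ideals of grade three.

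**Corollary C.** *Let $\operatorname{char}k=0$, and let $J\subset P=k[[y_1,\dots,y_n]]$ be a perfect ideal of grade three that is generically a complete intersection. Then $J$ is licci if and only if $J\otimes\omega_{P/J}$ is Cohen–Macaulay.*

**Theorem D.** *In characteristic zero, four general quartics generate a licci ideal of colength $44$ whose quotient has no broken Gorenstein structure.*

So (2)⇔(3) is true and (2)⇒(1) is false. We do not determine the least $d$ for which $H_d$ is nonreduced, and we do not prove Theorem B in positive characteristic.

### Methods and their sources

Theorem A is a dimension count on a plane section. It was suggested by the principle, due to Tyurin and Donaldson–Thomas, that restricting sheaves to an anticanonical surface has Lagrangian image.

For Theorem B we pass to a rigid model, as in Herzog [He]. We show that it carries a very large torus action, and that the weights satisfy a trace identity. We combine this with the generic links of Huneke and Ulrich [HU1, HU2] and their method of tracking degrees under links.

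For ideals already known to be licci, the grading with all first syzygies in one degree, and equations (6.1), appear in [GNW3]. The quadratic form of Section 5 is modelled on the root lattices used there. No Kac–Moody theory enters our proofs.

## 2. Proof of Theorem A

Let $\mathrm{Com}_d$ be the scheme of commuting triples. Its points are $S$-modules of length $d$ with a basis. Call a module *smoothable* if it lies in the closure of the locus of modules supported at $d$ distinct points. This closure is an irreducible component. Smoothability is preserved by direct sums and by $M\mapsto M^\vee=\operatorname{Hom}_k(M,k)$.

The Quot scheme of $\mathbb A^3$ is the quotient of an open subscheme of $\mathrm{Com}_d\times\mathbb A^{dr}$ by a free action of $\mathrm{GL}_d$, and $H_d$ is the case $r=1$. On a general $X$, smoothness and smoothability depend only on the formal neighbourhood of the support. So it suffices to treat $\mathrm{Com}_d$.

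We use the following theorem of Baranovsky [Ba], proved in all characteristics by Premet [Pr]:

> The variety $\mathcal N_m$ of pairs of commuting nilpotent $m\times m$ matrices is irreducible of dimension $m^2-1$.

In particular, the pairs whose first matrix is a single Jordan block form a dense open subset. We call these pairs *curvilinear*.

Suppose the theorem fails, and take $d$ minimal. Then the smooth locus of $\mathrm{Com}_d$ has a connected component $U$ containing no smoothable module.

**Step 1: reduction to one point.** Suppose a module in $U$ is a sum of two nonzero modules with disjoint supports. Its deformation functor is the product of theirs, so both are unobstructed. By minimality both are smoothable, a contradiction.

Thus every module in $U$ is supported at one point. Since $U$ is invariant under translations, the modules supported at the origin form a locus of dimension $\dim U-3$. Choose a smooth irreducible locally closed subvariety $U_0$ of this locus, of that dimension.

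Let $\mathcal M$ be the universal module on $U_0$. After shrinking $U_0$, the cokernel $\mathcal M/x\mathcal M$ and the kernel $\mathcal M[x]$ of multiplication by $x$ are free of some rank $m\geq1$, and they commute with base change. Writing the action of $y,z$ on each in an arbitrary basis gives two morphisms
$$\psi,\psi':U_0\times \mathrm{GL}_m\longrightarrow\mathcal N_m\subset \mathrm{Mat}_m^2 .$$

**Step 2: neither morphism is dominant.** Suppose $M/xM$ is curvilinear for some $M\in U_0$. By Nakayama's lemma $M\cong S/I$, and $I$ contains an element with nonzero linear term. So $\operatorname{Spec}S/I$ lies on a smooth surface, and is smoothable by [Fo]. This is a contradiction. If $M[x]$ is curvilinear, the same argument applies to $M^\vee$, because $M^\vee/xM^\vee=M[x]^\vee$.

Both images therefore have dimension at most $m^2-2$. Since the source is smooth, we have at every point
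$$\operatorname{rank}d\psi\le m^2-2,\qquad \operatorname{rank}d\psi'\le m^2-2. \tag{2.1}$$

**Step 3: constructing first-order deformations.** Fix $M\in U_0$. Let $T_0\subset\operatorname{Ext}^1_S(M,M)$ be the image of the tangent space of $U_0$. The tangent space of the smooth scheme $U$ surjects onto $\operatorname{Ext}^1_S(M,M)$, so $T_0$ has codimension at most $3$.

Take a minimal presentation over $k[[x]]$:
$$0\to k[[x]]^m\xrightarrow{\,p\,}k[[x]]^m\to M\to0,\qquad p(0)=0 .$$
Lift the actions of $y,z$ to matrices $Y,Z$ over $k[[x]]$. There are then matrices $Y',Z',W$ with
$$Yp=pY',\qquad Zp=pZ',\qquad YZ-ZY=pW. \tag{2.2}$$

Let $L$ be the set of tuples $(\dot p,\dot Y,\dot Z,\dot Y',\dot Z',\dot W)$ solving the linearization of (2.2). It is the kernel of a $k[[x]]$-linear map $k[[x]]^{6m^2}\to k[[x]]^{3m^2}$. Hence it is a direct summand of rank at least $3m^2$. Its image $L(0)$ under evaluation at $x=0$ thus has dimension at least $3m^2$.

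An element of $L$ defines a module $M_\varepsilon=\operatorname{coker}(p+\varepsilon\dot p)$, where $\varepsilon^2=0$. It is flat over $k[\varepsilon]$ because $p$ is injective. By (2.2), the matrices $Y+\varepsilon\dot Y$ and $Z+\varepsilon\dot Z$ induce commuting operators on it. This gives a $k$-linear map $L\to\operatorname{Ext}^1_S(M,M)$. The preimage $L_0$ of $T_0$ has codimension at most $3$, so
$$\dim L_0(0)\ge 3m^2-3. \tag{2.3}$$

**Step 4: the contradiction.** For an element of $L_0$, the deformation $M_\varepsilon$ is pulled back from $U_0$. So $M_\varepsilon/xM_\varepsilon=\operatorname{coker}(\varepsilon\dot p(0))$ is free of rank $m$ over $k[\varepsilon]$. This forces $\dot p(0)=0$.

The presentation now identifies both $M_\varepsilon/xM_\varepsilon$ and $M_\varepsilon[x]=\operatorname{Tor}_1^{k[[x]]}(M_\varepsilon,k)$ with $k[\varepsilon]^m$. On the first, $y,z$ act by the values at $0$ of $Y+\varepsilon\dot Y$ and $Z+\varepsilon\dot Z$. On the second they act by the primed matrices.

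Hence $(\dot Y(0),\dot Z(0))$ lies in the image of $d\psi$, and $(\dot Y'(0),\dot Z'(0))$ lies in the image of $d\psi'$. Both differentials are taken at points determined by $M$ and $p$. The entry $\dot W(0)$ contributes at most $m^2$ dimensions. By (2.1),
$$\dim L_0(0)\le 2(m^2-2)+m^2=3m^2-4 .$$
This contradicts (2.3). ∎

## 3. Linkage and gradings

From now on $\operatorname{char}k=0$.

### Links

Let $(O,\mathfrak m)$ be a regular local $k$-algebra and $I\subset O$ a perfect ideal of grade three. A *link* of $I$ is an ideal $(g):I$, where $g=(g_1,g_2,g_3)\subset I$ is a regular sequence.

By [PS], a link is perfect of grade three or is the unit ideal, and linking it by $g$ returns $I$. It is resolved by the dual of the mapping cone from the Koszul complex of $g$ to a resolution of $O/I$. In particular, links commute with any base change under which $g$ stays regular.

Let $\ell(I)\in\mathbb N\cup\{\infty\}$ be the least number of successive links leading from $I$ to the unit ideal. Thus $I$ is licci exactly when $\ell(I)<\infty$. We count the unit ideal as licci, with $\ell=0$. Localizations of licci ideals are licci.

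**Lemma 3.1** (Huneke–Ulrich [HU1, HU2]).

(a) *If $O\to O'$ is a local homomorphism of regular local $k$-algebras and $IO'$ has grade three, then $\ell(IO')=\ell(I)$.*

(b) *Let $I=(f_1,\dots,f_r)$ be proper. With new variables $x_{ij}$, put*
$$g_i=f_i+\sum_{j\ge4}x_{ij}f_j\qquad(i=1,2,3). \tag{3.1}$$
*Then $\ell((g):I)=\ell(I)-1$ in the ring $O[x]_{\mathfrak mO[x]}$.*

*Proof.* We recall the argument. Put $L_0=I$. Let $L_{j+1}$ be the link of $L_j$ by three generic linear combinations of its generators, whose coefficients form a matrix of variables $X_{j+1}$. If $L_j=(1)$, put $L_{j+1}=(1)$.

Every chain of links of $I$ arises by specializing the $X_i$ to matrices over $O$. Conversely, successively general matrices over $k$ give a chain of links. Therefore
$$\ell(I)\le j\iff L_j\not\subset\mathfrak mO[X_1,\dots,X_j].$$
This criterion proves (a). It also proves (b) with a full generic matrix $X_1$ in place of $(1\,|\,x)$. Writing $X_1=G\cdot(1\,|\,x)$, with $G$ a generic $3\times3$ matrix, and applying (a) gives (b). ∎

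### Gradings

Let $P=k[[y_1,\dots,y_n]]$, with maximal ideal $\mathfrak m$. Give the variables weights in a vector space $V$ over $\mathbb R$ or $k$. **No positivity is assumed.** A power series is homogeneous if all its monomials have the same weight. A graded module is the cokernel of a homogeneous matrix.

Such a grading amounts to an action of an algebraic torus that is rational modulo each power of $\mathfrak m$. As usual, graded modules have graded minimal resolutions, and finite filtrations by shifts of modules $P/\mathfrak p$ with $\mathfrak p$ a homogeneous prime.

**Lemma 3.2.** *Suppose the weights are scalars. Let $P^0$ be the quotient of $P$ by the variables of nonzero weight. Let $M$ be a graded module, and $\mathfrak r\subset P^0$ a prime such that $(M\otimes P^0)_{\mathfrak r}$ has finite length. Then*
$$\chi(M)=\sum_{i,w}(-1)^i\operatorname{length}\big((\operatorname{Tor}_i^P(M,P^0)_w)_{\mathfrak r}\big)\exp(ws)$$
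*vanishes at $s=0$ to order at least $\operatorname{codim}M-\operatorname{ht}\mathfrak r$.*

*Proof.* Use induction on $\dim M$. By additivity we may take $M=P/\mathfrak p$. If some variable $y$ of weight $w\ne0$ is not in $\mathfrak p$, then $\chi(M/yM)=(1-\exp(ws))\chi(M)$, and induction applies.

Otherwise $M=P^0/\mathfrak p^0$ for a prime $\mathfrak p^0$. If $\mathfrak p^0\ne\mathfrak r$, then $\chi(M)=0$. If $\mathfrak p^0=\mathfrak r$, then $\chi(M)=\prod(1-\exp(ws))$, the product being over the variables of nonzero weight. This has the required order. ∎

For a graded free resolution $G$ of $M$, define
$$m_j(M)=\sum_i(-1)^i\sum_{w\text{ a basis weight of }G_i}w^j\ \in\operatorname{Sym}^jV .$$
This is additive in $M$. Lemma 3.2 with $\mathfrak r=0$, applied after each linear form on $V$, gives
$$m_j(M)=0\quad\text{for }j<\operatorname{codim}M. \tag{3.2}$$

### Graded generic links

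Let $J=(f_1,\dots,f_r)\subset P$ be perfect of grade three. Let
$$F:\quad 0\to F_3\xrightarrow{d_3}F_2\xrightarrow{d_2}F_1\xrightarrow{d_1}F_0=P$$
be a graded resolution of $P/J$, not necessarily minimal, with $F_0$ generated in weight $0$. Denote the weights of $F_1,F_2,F_3$ by $a_i,b_j,c_l$, and their ranks by $r$, $r+t-1$, $t$.

After any reordering of the $f_i$, the elements (3.1) form a regular sequence in $P_1=P[[x]]$. They are homogeneous if $x_{ij}$ has weight $a_i-a_j$. We call $J_1=(g):JP_1$ a *generic link*. Put $\sigma=a_1+a_2+a_3$. The mapping cone, with the three split summands cancelled, resolves $P_1/J_1$ with weights
$$a'=(a_1,a_2,a_3,\ \sigma-c_1,\dots,\sigma-c_t),\qquad b'_j=\sigma-b_j,\qquad c'=(\sigma-a_i)_{i\ge4}. \tag{3.3}$$
We always iterate using these resolutions. If $J$ is not licci, all its iterated generic links are proper, by Lemma 3.1(a).

For a real-valued grading $\theta$, call a generic link *$\theta$-minimal* if the generators are ordered by increasing weight. The new variables then have weight $\le0$.

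Call $J$ *rigid* if every homomorphism $J\to P/J$ is induced by a derivation of $P$. Equivalently, every first-order deformation of $J$ is induced by an automorphism of $P[\varepsilon]$ that is the identity modulo $\varepsilon$.

**Lemma 3.3.**

(a) *A proper generic link of a rigid ideal is rigid.*

(b) *Let $\mathfrak q_\theta\subset P$ be generated by the variables of positive $\theta$-weight. Let $J_i\subset P_i$ be successive $\theta$-minimal links, with $J_0=J$. If $J_i\subset\mathfrak q_\theta P_i$ for all $i$, then $J_{\mathfrak q_\theta}$ is not licci.*

*Proof.* (a) Let $\tilde J_1$ be a first-order deformation of $J_1$, and lift $g$ to $\tilde g\subset\tilde J_1$. Then $\tilde J=(\tilde g):\tilde J_1$ is a first-order deformation of $JP_1$, and $\tilde J_1=(\tilde g):\tilde J$. By rigidity we may assume $\tilde J=JP_1[\varepsilon]$.

Since $JP_1=(g,f_4,\dots,f_r)$, we can choose the generators of $(\tilde g)$ in the form $\tilde g_i=g_i+\varepsilon\sum_{j\ge4}u_{ij}f_j$. The automorphism $1+\varepsilon\sum u_{ij}\,\partial/\partial x_{ij}$ preserves $\tilde J$ and takes $g$ to $\tilde g$. So it takes $J_1[\varepsilon]$ to $\tilde J_1$.

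(b) By Lemma 3.1, a finite value of $\ell\big((J_i)_{\mathfrak q_\theta P_i}\big)$ would drop by one at each step. By hypothesis it never reaches $0$. ∎

## 4. A rigid model and its torus

For $J\subset P$ perfect of grade three, write $R=P/J$, $\omega=\operatorname{Ext}^3_P(R,P)$ and $N=\operatorname{Hom}_P(J,R)$.

**Proposition 4.1.** *Suppose some smooth point of some $H_d$ is not licci. Then there is a non-licci perfect ideal $J\subset P=k[[y_1,\dots,y_n]]$ of grade three, with $R$ reduced, such that:*

- **(P1)** *the derivations $\partial/\partial y_1,\dots,\partial/\partial y_n$ minimally generate $N$;*
- **(P2)** *$J\otimes\omega$ is a maximal Cohen–Macaulay $R$-module;*
- **(P3)** *if $J_{\mathfrak q}$ is not licci, then every derivation preserving $J$ has all its coefficients in the prime $\mathfrak q$.*

*Proof.* Let $H$ be the smooth locus of $H_d$. Let $\mathcal Z\subset H\times\mathbb A^3$ be the universal family, with ideal $\mathcal J$ and normal sheaf $\mathcal N$. The scheme $\mathcal Z$ is Cohen–Macaulay. It is generically reduced by Theorem A, hence reduced.

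The Kodaira–Spencer map identifies $T_H$ with the pushforward of $\mathcal N$. So $\mathcal N$ is generated by derivations. The fibre of $\mathcal J\otimes\omega_{\mathcal Z/H}$ over $[I]$ is $I\otimes\omega_{S/I}$, which is dual to the tangent space $\operatorname{Hom}(I,S/I)$. Its dimension is constant, so this sheaf is flat over $H$, and hence maximal Cohen–Macaulay on $\mathcal Z$.

The set of points of $\mathcal Z$ at which $\mathcal J$ is not licci is closed under specialization. It is nonempty by Lemma 3.1(a). Choose a point of this set at which the number of generators of $\mathcal N$ is least. By semicontinuity we may take it to be closed. Complete at this point.

Suppose a derivation preserving the ideal is nonzero at the origin. In suitable coordinates it is $\partial/\partial u$, and the ideal is then generated by series not involving $u$ (Zariski's lemma). Repeating this, we write the completion as $(P[[u_1,\dots,u_e]],\,JP[[u_1,\dots,u_e]])$, where every derivation of $P$ preserving $J$ vanishes at the origin. Then $J$ is not licci, $R$ is reduced, and (P1) and (P2) hold.

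If $J_{\mathfrak q}$ is not licci, our choice of point shows that $N_{\mathfrak q}$ needs $n$ generators. So every relation among the $\partial/\partial y_i$ in $N$ has coefficients in $\mathfrak q$. This is (P3). ∎

Fix such a $J$ and its minimal resolution $F$. We will reach a contradiction in Section 6.

### The endomorphism complex

Let $K=\operatorname{End}(F)$, with terms $K^{-3},\dots,K^3$ and cohomology $\operatorname{Ext}^\bullet_P(R,R)$. Since $F^*$ resolves $\omega$,
$$H^0(K)=R,\qquad H^1(K)=N,\qquad H^2(K)=\operatorname{Tor}_1(\omega,R)=J\otimes\omega,\qquad H^3(K)=\omega .$$
Let $Z\subset K^1$ be the module of cocycles. Put
$$\mathfrak g=K^0\otimes k=\bigoplus_i\mathfrak{gl}(F_i\otimes k),\qquad \mathfrak s=\ker\big(\mathfrak g\xrightarrow{[d,-]}Z\otimes k\big).$$
There is an exact sequence
$$0\to\mathfrak g/\mathfrak s\to Z\otimes k\to N\otimes k\to0. \tag{4.1}$$

**Lemma 4.2.** *The module $Z$ has projective dimension at most one, and naturally $\operatorname{Tor}_1(Z,k)\cong(N\otimes k)^*$. Moreover $\dim\mathfrak s=\frac12\dim\mathfrak g$.*

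*Proof.* The module $Z$ is a second syzygy of $E=\operatorname{coker}(K^1\to K^2)$. The quotient $E/H^2(K)$ is a first syzygy of $\omega$, so it has projective dimension at most $2$. By (P2), $\operatorname{pd}E\le3$, and
$$\operatorname{Ext}^1(Z,P)=\operatorname{Ext}^3(E,P)=\operatorname{Ext}^3(J\otimes\omega,P)=\operatorname{Hom}(J\otimes\omega,\omega)=N .$$
Dualizing a minimal resolution of $Z$ gives the first two claims.

By (4.1) it follows that $\operatorname{rank}Z=\dim\mathfrak g/\mathfrak s$. Finally, $K$ is generically exact and $\operatorname{rank}K^i=\operatorname{rank}K^{-i}$. Hence $\operatorname{rank}Z=\frac12\operatorname{rank}K^0$. ∎

**Proposition 4.3.** *In suitable coordinates and bases, $(P,F)$ has a grading with rational weights in $V=\mathbb R^{r+t-1}$, such that $F_0$ has weight $0$ and the weights $b_j$ of $F_2$ are the standard basis of $V$.*

*Proof.* Let $\mathfrak A$ be the Lie algebra of pairs $(\xi,D)$, where $\xi$ is a derivation of $P$ and $D:F\to F$ is a $k$-linear chain map with $D(pu)=\xi(p)u+pD(u)$. In bases, $D=\xi+a$, where $a\in K^0$ and $\xi(d)=[d,a]$.

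Such a $\xi$ preserves $J$, so its coefficients lie in $\mathfrak m$ by (P1). Thus $\mathfrak A$ acts on $P/\mathfrak m^j$ and $F/\mathfrak m^jF$ for all $j$. Jordan decomposition on these finite-dimensional quotients passes to the limit. So $\mathfrak A$ contains the semisimple parts of its elements. Commuting semisimple elements can be diagonalized simultaneously by a choice of coordinates and bases. Each then defines a $k$-valued grading of $(P,F)$.

*The image of $\mathfrak A$ in $\mathfrak g$ is $\mathfrak s$.* If $[d,a]=\xi(d)$, then $[d,a]\in\mathfrak mZ$. Conversely, by (P1) the module $Z$ is generated by the partial derivatives of $d$ and the coboundaries. So $[d,a]\in\mathfrak mZ$ implies $[d,a-a']=\xi(d)$ for some derivation $\xi$ and some $a'\in\mathfrak mK^0$.

*The subalgebra $\mathfrak s$ is Lagrangian* for the nondegenerate quadratic form $\sum_i(-1)^i\operatorname{tr}(a|_{F_i\otimes k}^2)$ on $\mathfrak g$. The value of this form on an element of $\mathfrak s$ equals its value on the semisimple part. That value is $m_2(R)$ for a grading, so it is zero by (3.2). Thus $\mathfrak s$ is isotropic, and it has half the dimension by Lemma 4.2.

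Let $\mathfrak t\subset\mathfrak A$ be maximal among abelian subalgebras of semisimple elements, and diagonalize it. By maximality, $\mathfrak t$ consists of all $k$-valued weight assignments to the chosen coordinates and bases that make $d$ homogeneous. This linear space is defined over $\mathbb Q$.

Let $\bar{\mathfrak t}$ be the image of $\mathfrak t$ in $\mathfrak g$. Let $\mathfrak g^0$ be the centralizer of $\bar{\mathfrak t}$, and put $\mathfrak s^0=\mathfrak s\cap\mathfrak g^0$. The form pairs opposite weight spaces, so $\mathfrak s^0$ is Lagrangian in $\mathfrak g^0$. Also $\mathfrak g^0$ is a product of general linear algebras of total rank $2(r+t)$.

An element of $\mathfrak s^0$ lifts to an element of $\mathfrak A$ of $\mathfrak t$-weight zero. The semisimple part of this lift lies in $\mathfrak t$ by maximality. So each element of $\mathfrak s^0$ is the sum of an element of $\bar{\mathfrak t}$, which is central in $\mathfrak g^0$, and a nilpotent element. By the theorems of Engel and Lie, $\mathfrak s^0$ lies in the sum of $\bar{\mathfrak t}$ and the nilradical of a Borel subalgebra of $\mathfrak g^0$. Hence
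$$\tfrac12\dim\mathfrak g^0\le\dim\bar{\mathfrak t}+\tfrac12\big(\dim\mathfrak g^0-2(r+t)\big),$$
that is, $\dim\bar{\mathfrak t}\ge r+t$.

For a rational element of $\bar{\mathfrak t}$, the weights on $F_0\oplus F_2$ and those on $F_1\oplus F_3$ have the same sum of squares. So projection to the $r+t$ weights of $F_0\oplus F_2$ is injective on rational elements, and therefore bijective.

For each $j$, choose a rational element of $\mathfrak t$ with weight $1$ on the $j$-th basis vector of $F_2$ and weight $0$ on the other basis vectors of $F_0\oplus F_2$. Together these elements give the required grading. ∎

Fix this grading, and let $\alpha_1,\dots,\alpha_n\in V$ be the weights of the variables.

## 5. A trace identity

### A quadratic form on the weights

In $\operatorname{Sym}V$ put $A_p=\sum a_i^p$, $B_p=\sum b_j^p$ and $C_p=\sum c_l^p$. Write $A=A_1$ and $C=C_1$. By (3.2),
$$A+C=B_1,\qquad A_2+C_2=B_2. \tag{5.1}$$
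The next construction uses only (5.1) and the fact that the $b_j$ form a basis.

Adjoin a vector $o$ to $V$. Give $V\oplus\mathbb Ro$ the inner product for which $o$ and the $b_j+o$ are orthonormal. By (5.1),
$$\sum(a_i+o)^2+\sum(c_l+o)^2=o^2+\sum(b_j+o)^2 .$$
So the $a_i+o$ and $c_l+o$ form a second orthonormal basis. The two bases have the same sum, and this sum is orthogonal to $V$.

For $w,w'\in V$ define
$$v(w)=-\langle w,o\rangle,\qquad h(w)=\Big\langle w,\sum_l(c_l+o)\Big\rangle,\qquad \eta=t+1-v(C),$$
$$Q(w,w')=\eta\langle w,w'\rangle+v(w)h(w')+h(w)v(w'),\qquad Q(w)=Q(w,w).$$
The definitions give
$$v(b_j)=1,\qquad h(a_i)=1-\eta,\qquad h(c_l)=2-\eta,\qquad v(A)=r-2+\eta. \tag{5.2}$$

If $w$ is one of the $a_i,b_j,c_l$, then $|w+o|=1$, so $|w|^2=2v(w)$. Hence
$$Q(a_i)=2v(a_i),\qquad Q(b_j)=2\eta+2h(b_j),\qquad Q(c_l)=4v(c_l). \tag{5.3}$$

For every $w\in V$ we have $\langle w,C\rangle=h(w)+t\,v(w)$ and $\langle w,A\rangle=-h(w)+r\,v(w)$. Therefore
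$$Q(w,C)=2t\,v(w)+(t+1)h(w),\qquad Q(w,A)=r\,v(w)+(r-2)h(w). \tag{5.4}$$

A nonzero weight $\gamma$ of $\mathfrak g$ is a difference of two $a$'s, two $b$'s or two $c$'s. So $|\gamma|^2=2$ and $v(\gamma)h(\gamma)=0$, which gives
$$Q(\gamma)=2\eta. \tag{5.5}$$

**Proposition 5.1.** $\displaystyle\sum_{i=1}^n\big(Q(\alpha_i)-2\eta\big)\alpha_i=0.$

*Proof.* Let $p\in\{1,3\}$. Since $R$ is reduced, $N$ has rank three on every component of $\operatorname{Spec}R$. Prime filtrations and (3.2) then give $m_p(N)=3m_p(R)$.

By (P1), the weights of $N\otimes k$ are the $-\alpha_i$. Let $\gamma$ run over the weights of $\mathfrak s$, with multiplicity. Sequence (4.1) and Lemma 4.2 give
$$m_p(Z)=m_p(K^0)-\sum\gamma^p-2\sum\alpha_i^p .$$
The complex $0\to K^{-3}\to K^{-2}\to K^{-1}\to K^0\to Z\to0$ has cohomology $R$ at $K^0$ and $N$ at $Z$. Thus
$$2\sum\alpha_i^p+\sum\gamma^p=\Phi_p, \tag{5.6}$$
where
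$$\begin{aligned}\Phi_p&=m_p(K^{-1})-m_p(K^{-2})+m_p(K^{-3})-2m_p(R)\\&=\sum_{i,j}(b_j-a_i)^p+\sum_{j,l}(c_l-b_j)^p-\sum_{i,l}(c_l-a_i)^p+3(A_p-B_p+C_p).\end{aligned}$$
Expanding and using (5.1), we get
$$\Phi_1=(1-t)A+(r-1)C,$$
$$\Phi_3=(r-t-3)B_3-(r-4)A_3+(t+2)C_3+3A_2C-3C_2A .$$

Let $\Delta:\operatorname{Sym}^3V\to V$ be the linear map with $\Delta(w^3)=Q(w)w$. Then $\Delta(3w^2w')=Q(w)w'+2Q(w,w')w$.

Put $A^v=\sum v(a_i)a_i$ and $C^v=\sum v(c_l)c_l$. Contracting the second equation of (5.1) with $v$ and with $h$ gives
$$A^v+C^v=A+C,\qquad \sum h(b_j)b_j=(1-\eta)A+(2-\eta)C .$$
With (5.2)–(5.4) this yields
$$\Delta A_3=2A^v,\qquad \Delta B_3=2A+4C,\qquad \Delta C_3=4C^v,$$
$$\Delta(3A_2C)=2(r-2+\eta)C+4tA^v+2(t+1)(1-\eta)A,$$
$$\Delta(3C_2A)=4(t+1-\eta)A+2rC^v+2(r-2)(2-\eta)C .$$
In $\Delta\Phi_3$, both $A^v$ and $C^v$ have coefficient $4t+8-2r$. Substituting $A^v+C^v=A+C$ and collecting terms,
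$$\Delta\Phi_3=2\eta(1-t)A+2\eta(r-1)C=2\eta\,\Phi_1 .$$
Now insert (5.6). The terms involving $\gamma$ cancel by (5.5), and the proposition follows. ∎

### Invariance under links

**Lemma 5.2.** *The construction of $v,\eta,Q$ applies to the weights of every iterated generic link of $J$. It gives $v/\beta$ and $\eta/\beta$, where $\beta>0$ is the common $v$-weight of the basis of $F_2$ for that link. If $\eta\neq0$, it also gives $Q/\beta$.*

*Proof.* It suffices to treat one link. Equations (5.1) hold for it by (3.2). By (3.3),
$$\beta=v(b'_j)=v(\sigma)-1=2-\sum_{i\le3}\langle a_i+o,o\rangle\ge2-\sqrt3>0 .$$
The differences of the $b'_j$ span $\ker v$. So the $b'_j$ form a basis, and $v'=v/\beta$.

For a set $\kappa$ of $t+1$ indices, put $w_\kappa=\sum_{j\in\kappa}b_j$ and $\epsilon_\kappa=w_\kappa-C$. Then $v(\epsilon_\kappa)=\eta$. By (3.3) and (5.1), the analogous vector for the link and the complement of $\kappa$ is
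$$\sum_{j\notin\kappa}(\sigma-b_j)-\sum_{i\ge4}(\sigma-a_i)=\epsilon_\kappa .$$
Hence $\eta'=\eta/\beta$. Next,
$$Q(w_\kappa)=\eta(t+1)(t+2)+2(t+1)h(w_\kappa),$$
$$Q(w_\kappa,C)=2t(t+1)+(t+1)h(w_\kappa),\qquad Q(C)=4t(t+1)-\eta\,t(t+3).$$
So $Q(\epsilon_\kappa)=2\eta$.

Assume $\eta\ne0$. On $\ker v$, both $Q/\eta$ and $Q'/\eta'$ send $\sum u_jb_j$ to $\sum u_j^2$. Their difference is therefore $v$ times a linear form. That linear form vanishes on all the $\epsilon_\kappa$, and these span $V$. So $Q'/\eta'=Q/\eta$. ∎

## 6. Proofs of Theorem B and Corollary C

Licci ideals give smooth points by [Bu]; see also [JRS]. For the converse, we show that the ideal $J$ of Proposition 4.1 cannot exist.

Each linear form $\theta$ on $V$ defines a real-valued grading. We will use the following consequence of (P3).

> $(*)$ If all successive $\theta$-minimal links $J_i$, $i\geq0$, lie in $\mathfrak q_\theta P_i$, then $\theta(\alpha_j)>0$ whenever $\alpha_j\ne0$.

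Indeed, $J_{\mathfrak q_\theta}$ is not licci by Lemma 3.3(b). If $\alpha_j\ne0$, some Euler derivation of the grading has a nonzero multiple of $y_j$ as its $j$-th coefficient. This derivation preserves $J$, so $y_j\in\mathfrak q_\theta$ by (P3).

The hypothesis of $(*)$ holds in particular if all generators of all the $J_i$ have positive $\theta$-weight.

### Step 1: $v(\alpha_j)>0$ whenever $\alpha_j\neq0$

Consider any one of the successive $v$-minimal links $J_i$. Write the $v$-weights of its modules $F_1,F_2,F_3$ as $\beta-\lambda_j$, $\beta$ and $\beta+\mu_l$, with the $\lambda_j$ and the $\mu_l$ in decreasing order. By (3.2) and Lemma 5.2,
$$\beta>0,\qquad\sum\mu_l=\beta-\eta,\qquad\sum\lambda_j=2\beta-\eta,\qquad\sum\lambda_j^2+\sum\mu_l^2=\beta^2. \tag{6.1}$$
Here $\eta$ is the number attached to $J$, and does not depend on $i$.

By the last equation, all generators have weight $\ge0$. Suppose a generator is not in $\mathfrak q_vP_i$. Then it has weight $0$. So it is $f_1$, we have $\lambda_1=\beta$, and all other $\lambda_j$ and $\mu_l$ vanish. Its image in $P_i^0$ is nonzero, and is a nonunit because $J_i$ is proper.

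Apply Lemma 3.2 to $P_i/J_i$ and a height one prime $\mathfrak r\subset P_i^0$ containing this image. The weight $0$ part of $F\otimes P_i^0$ is multiplication by $f_1$, and the rest has weight $\beta$. So $\chi=u_0+u_1\exp(\beta s)$ with $u_0>0$. Such a function cannot vanish to order $2$, a contradiction.

Thus $J_i\subset\mathfrak q_vP_i$ for all $i$, and $(*)$ applies.

### Step 2: the case $\eta>0$ is impossible

Keep the same links, which are rigid by Lemma 3.3(a). Let $\mathfrak n_i\subset P_i$ be generated by the variables of negative $v$-weight. By Step 1, $\mathfrak n_0=0$.

**Claim.** *If $J_i\not\subset\mathfrak n_i$, then a generator $f_1$ of $J_i$ of least weight is not in $\mathfrak n_i$.*

For a set $\kappa$ of $t+1$ rows, let $\rho_\kappa:F_2\to P_i$ send $u$ to the corresponding maximal minor of the matrix $(d_3\,|\,u)$. This map has weight $\sum\mu_l-\beta=-\eta$, and $\rho_\kappa d_3=0$. Since $F^*$ is exact at $F_2^*$, we can write $\rho_\kappa=\varphi_\kappa d_2$, with $\varphi_\kappa:F_1\to P_i$ of weight $-\eta$.

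The values of $\rho_\kappa$ lie in the ideal of maximal minors of $d_3$. That ideal is contained in $\operatorname{Ann}\operatorname{coker}d_3^*=J_i$. So $\varphi_\kappa$ induces a homomorphism $J_i\to P_i/J_i$. Let $e_j$ be the basis of $F_1$. By rigidity there is a derivation $\xi$ of weight $-\eta$ with
$$\xi(f_1)-\varphi_\kappa(e_1)\in J_i .$$
This element has smaller weight than every generator of $J_i$, so it lies in $\mathfrak n_i$. Also $\xi(\mathfrak n_i)\subset\mathfrak n_i$, since $\xi$ has negative weight.

Suppose $f_1\in\mathfrak n_i$. Then $\varphi_\kappa(e_1)\in\mathfrak n_i$ for all $\kappa$. Over the fraction field of $P_i/\mathfrak n_i$ the complex $F$ is exact, because $J_i\not\subset\mathfrak n_i$. So $e_1=d_2u$ for some $u$ over this field. All the minors $\rho_\kappa(u)=\varphi_\kappa(e_1)$ vanish, so $u\in\operatorname{im}d_3$. This gives $e_1=0$, which is absurd. The claim follows.

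If $f_1\notin\mathfrak n_i$, then the element $g_1\in J_{i+1}$ of (3.1) is not in $\mathfrak n_{i+1}$. By induction, $f_1\notin\mathfrak n_i$ at every stage. This has three consequences.

- **All $\mu_l\ge0$.** Column $l$ of $d_3$ has entries of weight $\mu_l$, and it is nonzero modulo $\mathfrak n_i$.
- **All $\lambda_j\ge0$.** For $j\ne1$, row $j$ of $d_2$ has entries of weight $\lambda_j$. By the Koszul relation $f_1e_j-f_je_1$, they generate an ideal containing $f_1$. Also $\lambda_1\ge\lambda_2$.
- **$\lambda_1<\beta$.** An element of $\mathfrak q_vP_i$ of weight $0$ lies in $\mathfrak n_i$, so $f_1$ cannot have weight $0$.

We now argue as in Noether's inequality for plane Cremona maps. If $\mu_1\le\beta-\lambda_1-\lambda_2$, then (6.1) gives
$$\begin{aligned}\beta^2&\le\lambda_1^2+\lambda_2(2\beta-\eta-\lambda_1)+(\beta-\lambda_1-\lambda_2)(\beta-\eta)\\&=\beta^2-(\beta-\lambda_1)(\lambda_1-\lambda_2+\eta)<\beta^2 .\end{aligned}$$
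So $\lambda_1+\lambda_2+\mu_1>\beta$, that is, $v(a_1+a_2-c_1)<0$.

By (3.3), the next link has $\beta'=v(\sigma)-\beta$, and has generators of weights $a_1$, $a_2$ and $\sigma-c_1$. The minimal link after it therefore has
$$\beta''\le v(a_1+a_2+\sigma-c_1)-\beta'=\beta+v(a_1+a_2-c_1)<\beta .$$
All these numbers are positive rationals with a common denominator. They cannot decrease forever, a contradiction.

### Step 3: the case $\eta\le0$ is impossible

Equations (6.1) hold for every iterated generic link. If $\lambda_1=\beta$, they give $\eta=\beta>0$. So when $\eta\le0$, every generator of every iterated link has positive $v$-weight. In particular, some $\alpha_j$ is nonzero.

We show that $Q(\alpha_j)>2\eta$ whenever $\alpha_j\ne0$.

Suppose $\eta=0$. By (5.2), $h(a_i)=1$ and $h(c_l)=2$. By (3.3), these values persist under all links. So $(*)$ gives $h(\alpha_j)>0$. Hence $Q(\alpha_j)=2v(\alpha_j)h(\alpha_j)>0$.

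Suppose $\eta<0$. Then $Q$ is negative definite on the hyperplane $\ker v$, and $Q(a_1)=2v(a_1)>0$. So $Q$ is Lorentzian, and
$$\mathcal C=\{w\in V: Q(w)\ge0,\ v(w)\ge0\}$$
is a closed convex cone with $v>0$ on $\mathcal C\setminus0$. By (5.3) and Lemma 5.2, the weights of all generators of all iterated links lie in $\mathcal C\setminus0$.

If $\alpha_j\notin\mathcal C$, there is a linear form $\theta$ that is nonnegative on $\mathcal C$ and negative on $\alpha_j$. After adding a small positive multiple of $v$, it is positive on $\mathcal C\setminus0$ and still negative on $\alpha_j$. This contradicts $(*)$. Hence $Q(\alpha_j)\ge0>2\eta$.

In both cases Step 1 gives
$$\sum_j\big(Q(\alpha_j)-2\eta\big)v(\alpha_j)>0 .$$
This contradicts Proposition 5.1, and Theorem B is proved. ∎

### Proof of Corollary C

Choose coordinates so that $R=P/J$ is finite free, say of rank $d$, over $\Lambda=k[[y_4,\dots,y_n]]$. This gives a family of subschemes of $\mathbb A^3$. Its generic fibre is a local complete intersection, hence smoothable. So its special fibre $S/I$ is smoothable.

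The $\Lambda$-module $J\otimes\omega$ has rank $3d$. Its special fibre is dual to the tangent space $\operatorname{Hom}(I,S/I)$. It is Cohen–Macaulay exactly when it is free, which happens exactly when this tangent space has dimension $3d$. Since $I$ is smoothable, that means $[I]$ is a smooth point. By Theorem B and Lemma 3.1(a), this is equivalent to $J$ being licci. ∎

## 7. Proof of Theorem D

We need only the first step in the definition from [JRS]. If a finite algebra $R$ is not Gorenstein and has a broken Gorenstein structure, then there is an exact sequence
$$0\to\mathcal K\to R\to R_0\to0,$$
where $R_0$ is a nonzero Gorenstein quotient, and $\mathcal K$ or $\mathcal K^\vee$ is cyclic.

Let $I=(q_1,\dots,q_4)$ be generated by general quartics, and let $R=S/I$. An almost complete intersection is linked to a Gorenstein ideal, and Gorenstein ideals of grade three are licci [Wa]. So $I$ is licci.

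By Stanley's theorem [St], multiplication by $(x+y+z)^4$ has maximal rank in each degree of $S/(x^4,y^4,z^4)$. So $R$ has Hilbert function $(1,3,6,10,11,9,4)$. Thus $R$ has length $44$ and socle dimension at least $4$. Moreover, the $q_i$ have no nonzero syzygy with coefficients of degree at most $2$.

Suppose a sequence as above exists. If $\mathcal K^\vee$ were cyclic, the socle of $R$ would have dimension at most $2$. So $\mathcal K$ is cyclic. Working in $k[[x,y,z]]$, we obtain $f\in\mathfrak m\setminus I$ such that $G=I+(f)$ is Gorenstein. Its minimal number of generators is odd [Wa], hence $3$ or $5$.

**Three generators.** By Nakayama's lemma $f\notin I+\mathfrak mG$. After a linear change of the $q_i$, we have $G=(q_1,q_2,f)$. For each nonzero $q\in\langle q_3,q_4\rangle$, write
$$q-u_1q_1-u_2q_2=uf .$$
Here $u\in\mathfrak m$, since $f\notin I$. Taking initial forms shows that the quartic $q-u_1(0)q_1-u_2(0)q_2$ is reducible. So $\mathbb P(I_4)$ contains infinitely many reducible quartics. But reducible quartics form a locus of dimension $11$ in $\mathbb P^{14}$, and a general $\mathbb P^3$ meets this locus in a finite set.

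**Five generators.** By the Buchsbaum–Eisenbud theorem [BE], the elements $q_1,\dots,q_4,f$ are, up to a common unit, the signed Pfaffians of a skew-symmetric $5\times5$ matrix with entries in $\mathfrak m$. Expanding along its last column gives
$$(q_1,\dots,q_4)^T=Yu,$$
where $Y$ is a skew-symmetric $4\times4$ matrix with entries in $\mathfrak m$ and $u$ is a column vector.

Then $\sum u_iq_i=u^TYu=0$, so $u$ has order at least $3$. Taking terms of degree four, we may assume that $Y$ is linear and $u$ is cubic. Such pairs depend on $6\cdot3+4\cdot10=58$ parameters, while quadruples of quartics depend on $60$. This contradicts generality. ∎
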